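# On the density problem in Carnot groups: Preiss's theorem for sub-Laplacians

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Preiss's density theorem in codimension one in every Carnot group, for the two densities canonically attached to a sub-Laplacian. A finite measure is intrinsically rectifiable of codimension one if and only if it has a density with respect to the balls defined by the fundamental solution, and if and only if it has a density with respect to the heat kernel. Among non-Abelian Carnot groups, such a characterization was known only for the Heisenberg groups with the Korányi distance. Rectifiability already follows when the upper and lower densities are sufficiently close, so the result extends to an open set of gauges with no smoothness assumption. Finally, we prove Marstrand's theorem for the heat kernel in every Carnot group and every dimension: the exponent is an integer, and at almost every point some tangent is flat.

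## 1 Introduction

In Euclidean spaces the rectifiability of a measure can be read from the mass of small balls alone.

**Theorem 1.1** (Marstrand [19], Preiss [23]). *Let $h>0$ and let $\phi$ be a nonzero Radon measure on $\mathbb R^n$. Suppose that $\lim_{r\to0}r^{-h}\phi(B(x,r))$ exists in $(0,+\infty)$ for $\phi$-almost every $x$. Then $h$ is an integer and $\phi$ is $h$-rectifiable.*

The *density problem* asks for the analogue of this statement in a Carnot group $\mathbb G$ of homogeneous dimension $Q$. Following [22, 3], a Radon measure is *$\mathscr P_h$-rectifiable* if, at almost every point, its lower and upper $h$-densities are positive and finite and its tangents are Haar measures of a single homogeneous subgroup. Antonelli and Merlo [3] proved that such a measure has a density whenever its tangents are complemented. Their theorem holds in every Carnot group.

Much less is known about the converse. Chousionis and Tyson [6] proved Marstrand's theorem in the Heisenberg groups $\mathbb H^n$ with the Korányi distance, using the method of Kirchheim and Preiss [17], which also applies to other polynomial gauges. Merlo [21, 22] proved Preiss's theorem in codimension one in $\mathbb H^n$ with the same distance. The one-dimensional case in $\mathbb H^1$ follows from [5, 4]. Related results concern sets with unit Hausdorff density [14] and Marstrand's theorem in normed planes [9].

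The proof in [21] rests on explicit computations with the quartic polynomial defining the Korányi norm. To our knowledge, no codimension-one version of Preiss's theorem was available in any other non-Abelian Carnot group.

### 1.1 The densities of a sub-Laplacian

The Euclidean and Korányi norms share a property that makes sense in every Carnot group: they are powers of a fundamental solution.

Let $X_1,\dots,X_m$ be any basis of the first layer of $\mathbb G$. Let $\mathcal L=\sum X_i^2$, and let $p_t$ be its heat kernel. If $Q\ge3$, which excludes only $\mathbb R$ and $\mathbb R^2$, set
$$
\Gamma:=\int_0^\infty p_t\,dt,\qquad N:=\Gamma^{1/(2-Q)},\qquad B_N(x,r):=\{y:N(x^{-1}y)\le r\}.
$$
The function $N$ is the *Folland gauge* of $\mathcal L$. On $\mathbb H^n$, and more generally on groups of Heisenberg type with their standard sub-Laplacian, it is a multiple of the Korányi–Kaplan norm and induces a distance [15, 7]. In general there is no explicit formula for $N$, and we assume no triangle inequality for it.

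**Definition 1.1.** Let $h>0$. A finite Borel measure $\phi$ on $\mathbb G$ has *gauge $h$-density*, respectively *heat $h$-density*, if
$$
\lim_{r\to0}\frac{\phi(B_N(x,r))}{r^h},\qquad\text{respectively}\qquad
\lim_{t\to0}\,t^{(Q-h)/2}\int p_t(y^{-1}x)\,d\phi(y),\tag{1.1}
$$
exists in $(0,+\infty)$ for $\phi$-almost every $x$.

In $\mathbb R^n$ both conditions are equivalent to the hypothesis of Theorem 1.1, the second by Karamata's Tauberian theorem.

### 1.2 Results

A *$C^1_{\mathrm H}$-hypersurface* is locally the zero set of a continuous function with continuous, nonvanishing horizontal gradient. We call $\phi$ *$C^1_{\mathrm H}$-rectifiable* if it is absolutely continuous with respect to the spherical measure $\mathcal S^{Q-1}$ and is concentrated on countably many such hypersurfaces. Our main result is the following.

**Theorem 1.2** (Preiss's theorem in codimension one). *Let $\mathbb G$ be a Carnot group with $Q\ge3$, let $\mathcal L$ be a sub-Laplacian on it, and let $\phi$ be a finite Borel measure. The following are equivalent:*

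1. *$\phi$ is $C^1_{\mathrm H}$-rectifiable;*
2. *$\phi$ is $\mathscr P_{Q-1}$-rectifiable;*
3. *$\phi$ has gauge $(Q-1)$-density;*
4. *$\phi$ has heat $(Q-1)$-density.*

The new implications are (3)$\Rightarrow$(1) and (4)$\Rightarrow$(1). For the standard sub-Laplacian of $\mathbb H^n$ the first is Merlo's theorem, of which we obtain a short proof. As in [23], the limits need not exist exactly.

**Theorem 1.3** (Stability). *In the setting of Theorem 1.2 there is $\tau=\tau(\mathbb G,\mathcal L)>0$ with the following property. Suppose that one of the two quantities in (1.1), with $h=Q-1$, satisfies*
$$
0<\limsup\le(1+\tau)\liminf<+\infty\qquad\phi\text{-almost everywhere}.
$$
*Then $\phi$ is $C^1_{\mathrm H}$-rectifiable. Consequently, Theorem 1.2 remains true if $N$ is replaced by any continuous homogeneous gauge $N'$ with $N\le N'\le(1+\tau)^{1/(Q-1)}N$.*

For the heat density we also have a result in every dimension.

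**Theorem 1.4** (Marstrand's theorem for the heat kernel). *Let $\mathcal L$ be a sub-Laplacian on a Carnot group, let $h>0$, and let $\phi\ne0$ have heat $h$-density. Then $h$ is an integer. Moreover, for $\phi$-almost every $x$, the set $\mathrm{Tan}_h(\phi,x)$ contains a Haar measure of a homogeneous subgroup of dimension $h$.*

The proof of Theorem 1.4 works for every nonzero, nonnegative, positive definite Schwartz kernel.

We do not settle the density problem for arbitrary homogeneous distances. In higher codimension we obtain one flat tangent at almost every point, not rectifiability. Theorems 1.2 and 1.4 rely only on published results. In step at least three, Theorem 1.3 also uses the recent preprint [24].

We now describe the proofs. Since the kernels are not assumed analytic, the method of [17] is unavailable. Instead, by iterating tangents as in [19, 2], we reach a support on which every smooth function that vanishes does so to infinite order. This is reminiscent of the Markov property in [13]. All derivatives of the potentials then vanish on the support. Positive definiteness turns this into invariance under translations, one central direction at a time. For the gauge, the equation $\mathcal L\Gamma=0$ replaces positive definiteness.

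The second step shows that a uniform measure which is almost flat at infinity is flat. As in Kowalski–Preiss [18] and Merlo [21], the support lies in a quadric and has no holes in its noncharacteristic part. We then replace their moment and curvature computations by two arguments. Counting sheets shows that the support bounds a vertical convex set. The Green potential of the measure vanishes on the support, and the Phragmén–Lindelöf principle forces that set to be a halfspace. In Euclidean spaces, a link between uniform measures and harmonic functions appears in Kenig–Toro [16].

Preiss's continuity argument in the scale and Merlo's criterion [22] complete the proof.

## 2 Preliminaries

### 2.1 Carnot groups and sub-Laplacians

We identify $\mathbb G$ with its Lie algebra $V_1\oplus\dots\oplus V_\kappa\cong\mathbb R^n$ through the exponential map, and write $x=(x_1,\dots,x_\kappa)$. Thus $x^{-1}=-x$ and $\delta_rx=(rx_1,\dots,r^\kappa x_\kappa)$.

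The scalar product on $V_1$ makes $X_1,\dots,X_m$ orthonormal. The left-invariant field associated with $e\in V_1$ is $X_e$, and $\nabla_{\mathrm H}$ is the horizontal gradient. We use the Carnot–Carathéodory distance $d$, with $\|x\|:=d(0,x)$. Closed balls are denoted by $B(x,r)$ and open balls by $B^\circ(x,r)$.

The dimension of a homogeneous subgroup always means its homogeneous dimension. The subgroups of dimension $Q-1$ are the vertical hyperplanes
$$
\mathbb V_e:=\{x:\langle x_1,e\rangle=0\},\qquad e\in V_1\setminus\{0\}.
$$

We use the following facts from [10, 11]. The function $p_1$ is nonnegative and Schwartz, and
$$
p_t(x)=t^{-Q/2}p_1(\delta_{1/\sqrt t}x)=p_t(x^{-1}),\qquad
p_1(y^{-1}x)=\int p_{1/2}(y^{-1}z)\,p_{1/2}(x^{-1}z)\,dz.
$$
Hence $p_1(0)>0$ and $p_1$ is *positive definite*: all matrices $(p_1(x_j^{-1}x_i))_{i,j}$ are positive semidefinite.

If $Q\ge3$, the function $\Gamma$ is symmetric, homogeneous of degree $2-Q$, and smooth and positive away from $0$. Moreover $-\mathcal L\Gamma$ is the Dirac mass at $0$.

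Fix a smooth nonincreasing function $\omega:[0,\infty)\to[0,1]$ which has compact support and equals $1$ near $0$. Since $\mathcal LN^{2-Q}=0$ away from the origin,
$$
\mathcal L(\omega\circ N)=|\nabla_{\mathrm H}N|^2\,\psi(N),\qquad
\psi(s):=s^{1-Q}\big(s^{Q-1}\omega'(s)\big)'.\tag{2.1}
$$

### 2.2 Potentials, uniform measures and tangents

Fix $h>0$. For a Radon measure $\phi$ let
$$
\phi_{x,r}(A):=r^{-h}\phi(x\,\delta_rA).
$$
The set $\mathrm{Tan}_h(\phi,x)$ consists of the weak limits of $\phi_{x,r_i}$ along sequences $r_i\to0$. We fix a distance $D$ inducing the weak topology on Radon measures, which is separable and metrizable.

A *kernel* is a Schwartz function $k\ge0$ with $k(0)>0$ and $k(x^{-1})=k(x)$. Its potentials are
$$
U_r\phi(x):=\int k_r(y^{-1}x)\,d\phi(y),\qquad k_r:=r^{-h}\,k\circ\delta_{1/r}.
$$
They satisfy $U_s(\phi_{x,r})(z)=U_{rs}\phi(x\,\delta_rz)$.

For $0\le\tau\le1$, we call a finite measure $\phi$ *$\tau$-pinched* if, for $\phi$-almost every $x$,
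$$
0<\theta(x):=\liminf_{r\to0}U_r\phi(x)\le\limsup_{r\to0}U_r\phi(x)\le(1+\tau)\theta(x)<+\infty.
$$
For $k=p_1$, the potential $U_{\sqrt t}\phi$ is the second quantity in (1.1). For $k=\omega\circ N$,
$$
U_r\phi(x)=\int_0^\infty\frac{\phi(B_N(x,rs))}{(rs)^h}\,s^h|\omega'(s)|\,ds.
$$
Thus a measure with heat or gauge density is $0$-pinched for the corresponding kernel. Under the hypothesis of Theorem 1.3 it is $\tau$-pinched.

**Definition 2.1.** We let $\mathcal U_\tau$ be the set of Radon measures $\nu$ with $0\in\operatorname{supp}\nu$ and
$$
1\le U_r\nu\le1+\tau\quad\text{on }\operatorname{supp}\nu,\qquad\text{for every }r>0.
$$
The elements of $\mathcal U:=\mathcal U_0$ are called *uniform*. A family of measures is *invariant* if it is stable under $\nu\mapsto\nu_{y,s}$ for all $y\in\operatorname{supp}\nu$ and $s>0$.

**Lemma 2.1.** *There is $C$ such that $C^{-1}r^h\le\nu(B(x,r))\le Cr^h$ for all $\nu\in\mathcal U_1$, $x\in\operatorname{supp}\nu$ and $r>0$. If $\nu_i\in\mathcal U_1$ and $\nu_i\rightharpoonup\nu$, then the supports converge in the Kuratowski sense and $U_r\nu_i\to U_r\nu$ in $C^\infty_{\rm loc}$. Each $\mathcal U_\tau$ is compact and invariant.*

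*Proof.* The upper bound holds because $k$ is bounded below near $0$. By that bound and the decay of $k$,
$$
1\le U_r\nu(x)\le\|k\|_\infty r^{-h}\nu(B(x,Mr))+C/M,
$$
which gives the lower bound when $M$ is large. The lower bound implies convergence of the supports. The upper bound controls the tails of the integrals defining the potentials and their derivatives. The remaining assertions follow. ∎

The next statement is the usual principle on tangents of tangents [23, 20], adapted to kernels.

**Lemma 2.2.** *Let $\phi$ be $\tau$-pinched. For $\phi$-almost every $x$, the lower and upper $h$-densities of $\phi$ are positive and finite, and $\theta(x)^{-1}\mathrm{Tan}_h(\phi,x)$ is a nonempty, closed, invariant subset of $\mathcal U_\tau$.*

*Proof.* Since $\phi$ is finite, $\sup_rU_r\phi(x)<\infty$ almost everywhere. As in Lemma 2.1, it follows that $\phi(B(x,r))\le C_xr^h$ for all $r$ and that the lower density is positive. Hence tangents exist, their supports contain $0$, and potentials converge along blow-ups. The Lebesgue density theorem also holds for $\phi$; see [3, Section 2.2].

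Suppose that $x$ is a density point of a closed set $A$, that $\phi_{x,r_i}\rightharpoonup\nu$, and that $z\in\operatorname{supp}\nu$. Then there are $y_i\in A$ with $\delta_{1/r_i}(x^{-1}y_i)\to z$. Consequently, for every $s>0$,
$$
U_{sr_i}\phi(y_i)\to U_s\nu(z),\qquad \phi_{y_i,sr_i}\rightharpoonup\nu_{z,s}.
$$
We apply this to the closed sets
$$
\{y:a\le U_r\phi(y)\le b\ \text{ for all }r<1/j\},\qquad
\{y:\phi_{y,r}\notin\mathcal O\ \text{ for all }r<1/j\},
$$
where $a,b\in\mathbb Q$, $j\in\mathbb N$, and $\mathcal O$ ranges over a countable basis of the weak topology. Almost every $x$ is a density point of each of these sets that contains it.

The first family gives $\theta(x)^{-1}\nu\in\mathcal U_\tau$. If $\nu_{z,s}$ were not a tangent at $x$, then $x$ would belong to a set of the second family with $\nu_{z,s}\in\mathcal O$. This contradicts the convergence above. ∎

For a homogeneous subgroup $\mathbb V$ of dimension $h$, let $\lambda_{\mathbb V}$ be its Haar measure normalized by $\int k\,d\lambda_{\mathbb V}=1$. These measures belong to $\mathcal U$, and we call them *flat*.

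**Lemma 2.3.** *If $\nu\in\mathcal U$ is supported in a homogeneous subgroup $\mathbb V$ of dimension $h$, then $\nu=\lambda_{\mathbb V}$.*

*Proof.* By Lemma 2.1, $\nu=f\lambda_{\mathbb V}$ with $f$ bounded. At Lebesgue points $U_r\nu\to f$ as $r\to0$, so $f$ is the indicator function of $\operatorname{supp}\nu$. Also $U_r\nu(0)=U_r\lambda_{\mathbb V}(0)$ for every $r$. Since $k>0$ near $0$, letting $r\to\infty$ gives $f=1$ almost everywhere. ∎

### 2.3 Two rectifiability theorems

**Theorem 2.4** (Merlo [22, Theorem 3]). *A Radon measure on a Carnot group is $C^1_{\mathrm H}$-rectifiable if and only if, at almost every point, its lower and upper $(Q-1)$-densities are positive and finite and all its $(Q-1)$-tangents are Haar measures of vertical hyperplanes.*

The next result is needed only for Theorem 1.3.

**Theorem 2.5** ([12] in step two; Verzellesi [24, Theorem 1.1] in general). *The reduced boundary of a set of locally finite horizontal perimeter in a Carnot group is covered, up to an $\mathcal S^{Q-1}$-null set, by countably many $C^1_{\mathrm H}$-hypersurfaces.*

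The perimeter measure is concentrated on the reduced boundary and is absolutely continuous with respect to $\mathcal S^{Q-1}$; see [1].

## 3 Existence of flat tangents

**In this section $h>0$ is arbitrary, $k$ is a kernel, and $\mathcal T\subseteq\mathcal U$ is nonempty, closed and invariant.**

We first find an element of $\mathcal T$ whose support cannot be flattened further by blowing up. We then treat positive definite kernels and the Folland gauge separately.

**Definition 3.1.** Let $\mathbb W$ be a homogeneous subgroup with Lie algebra $\mathfrak w=\bigoplus_j\mathfrak w_j$, where $\mathfrak w_j\subseteq V_j$. Given a closed set $\Sigma\subseteq\mathbb W$, let $I(\Sigma)$ be the ideal of smooth functions on $\mathbb W$ vanishing on $\Sigma$. We say that $\Sigma$ is *thick in $\mathbb W$* if every left-invariant field in $\mathfrak w$ preserves $I(\Sigma)$.

**Proposition 3.1.** *Some $\nu\in\mathcal T$ has support thick in a homogeneous subgroup.*

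*Proof.* Choose $\nu\in\mathcal T$ and a homogeneous subgroup $\mathbb W\supseteq\Sigma:=\operatorname{supp}\nu$ so that $\dim\mathbb W$ is as small as possible.

Suppose that $\Sigma$ is not thick, and let $j$ be the least index such that $\mathfrak w_j$ does not preserve $I(\Sigma)$. There are $f\in I(\Sigma)$ and $x\in\Sigma$ such that the linear form $\xi(Y):=Yf(x)$ on $\mathfrak w_j$ is nonzero.

Every product of fields of weights less than $j$, applied to $f$, vanishes at $x$. In particular $\xi$ vanishes on $[\mathfrak w,\mathfrak w]\cap\mathfrak w_j$. Therefore
$$
\mathbb W':=\{z\in\mathbb W:\xi(z_j)=0\}
$$
is a proper homogeneous subgroup of $\mathbb W$.

Insert $Z=\sum_i r^iz_i$ in Taylor's formula
$$
f(x\exp Z)=\sum_{l=0}^{j}\frac{Z^lf(x)}{l!}+O(|Z|^{j+1}).
$$
The only term of weight at most $j$ that survives is $r^j\xi(z_j)$. Thus $r^{-j}f(x\,\delta_rz)\to\xi(z_j)$ locally uniformly on $\mathbb W$. Every tangent of $\nu$ at $x$ is then supported in $\mathbb W'$. These tangents belong to $\mathcal T$, contradicting the minimality of $\dim\mathbb W$. ∎

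**Proposition 3.2.** *If $k$ is positive definite, then $\mathcal T$ contains a flat measure. In particular $h$ is an integer.*

*Proof.* Let $\mathbb W$ be given by Proposition 3.1. Let $\mathcal T_0$ consist of those $\nu\in\mathcal T$ which are supported in $\mathbb W$ and satisfy
$$
Z^2U_r\nu=0\quad\text{on }\operatorname{supp}\nu,\qquad\text{for all }Z\in\mathfrak w,\ r>0.\tag{3.1}
$$
Thickness, applied to $U_r\nu-1$, shows that $\mathcal T_0$ is nonempty. This family is closed and invariant.

Order a homogeneous basis $Z_1,Z_2,\dots$ of $\mathfrak w$ by nonincreasing weight. Then $\mathbb N_l:=\exp\operatorname{span}(Z_1,\dots,Z_l)$ is normal in $\mathbb W$, and $Z_{l+1}$ is central modulo $\mathbb N_l$. We show by induction that some element of $\mathcal T_0$ is invariant under right translations by $\mathbb N_l$.

Suppose that $\nu\in\mathcal T_0$ has this property for $\mathbb N_l$. Put $Z:=Z_{l+1}$ and $a:=\exp(tZ)$. By Weil's formula,
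$$
\int f\,d\nu=\int_{\mathbb W/\mathbb N_l}\int_{\mathbb N_l}f(yv)\,dv\,d\bar\nu(y\mathbb N_l)
$$
for a measure $\bar\nu$ on the quotient. Conjugations preserve the Haar measure of $\mathbb N_l$. Hence $\nu$ is also left-invariant under $\mathbb N_l$, and its left and right translates by $a$ coincide. For $x\in\mathbb W$ this gives
$$
\int k_r((ya)^{-1}x)\,d\nu(y)=U_r\nu(a^{-1}x)=U_r\nu(xa^{-1}).
$$
Differentiating at $t=0$, we obtain
$$
\int Z_yk_r(y^{-1}x)\,d\nu(y)=-ZU_r\nu(x).\tag{3.2}
$$

Fix $r$ and set $K(x,y):=Z_xZ_yk_r(y^{-1}x)$. This function is symmetric and decays rapidly in $d(x,y)$. By (3.1) and (3.2), $\int K(x,y)\,d\nu(y)=0$ for $x\in\operatorname{supp}\nu$.

For $R\ge1$, let $\chi$ be a $1/R$-Lipschitz cutoff equal to $1$ on $B(0,R)$ and supported in $B(0,2R)$. Then
$$
\iint K(x,y)\chi(x)\chi(y)\,d\nu\,d\nu
=-\frac12\iint K(x,y)\big(\chi(x)-\chi(y)\big)^2d\nu\,d\nu\le C_rR^{h-2}.\tag{3.3}
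$$

The smooth kernel $k_r(y^{-1}x)$ defines a positive semidefinite form $\langle\cdot,\cdot\rangle_r$ on compactly supported distributions on $\mathbb W$. The left side of (3.3) is $\langle\Lambda,\Lambda\rangle_r$, where $\Lambda(f):=\int\chi\,Zf\,d\nu$. For $g\in C_c(\mathbb W)$, the Cauchy–Schwarz and Young inequalities give
$$
\langle\Lambda,g\rangle_r^2\le C_rR^{h-2}\,\|k_r\|_{L^1(\mathbb W)}\|g\|_{L^2(\mathbb W)}^2.
$$
By duality, the function $x\mapsto\int\chi(y)Z_yk_r(y^{-1}x)\,d\nu(y)$ has squared $L^2(\mathbb W)$ norm at most $C_rR^{h-2}$. By (3.2), on $\mathbb W\cap B(0,R/2)$ it equals $-ZU_r\nu$ up to an error decaying faster than any power of $R$. Hence
$$
\int_{\mathbb W\cap B(0,R/2)}|ZU_r\nu|^2\le C_rR^{h-2}.
$$

For $1\le L\le R/4$, Fubini's theorem and Lemma 2.1 now give
$$
\frac1{\nu(B(0,R/4))}\int_{B(0,R/4)}\Big(\int_{\mathbb W\cap B(x,L)}|ZU_r\nu|^2\Big)d\nu(x)\le C_rL^hR^{-2}.
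$$
Taking $R$ large, we can choose $x_i\in\operatorname{supp}\nu$ such that
$$
\sum_{j\le i}\int_{\mathbb W\cap B(x_i,i)}|ZU_{1/j}\nu|^2\longrightarrow0.
$$
Any limit $\nu'$ of $\nu_{x_i,1}$ belongs to $\mathcal T_0$, is right-invariant under $\mathbb N_l$, and satisfies $ZU_{1/j}\nu'=0$ on all of $\mathbb W$ for every $j$.

Suitable multiples of $U_{1/j}\nu'$, viewed as densities on $\mathbb W$, converge weakly to $\nu'$. Thus $\nu'$ is also right-invariant under $\exp(\mathbb RZ)$, which completes the induction.

We have found a Haar measure of $\mathbb W$ in $\mathcal T$. By Lemma 2.1, $\dim\mathbb W=h$. ∎

*Proof of Theorem 1.4.* Apply Lemma 2.2 and Proposition 3.2 with $k=p_1$. ∎

**Proposition 3.3.** *If $Q\ge3$, $k=\omega\circ N$ and $h=Q-1$, then $\mathcal T$ contains a flat measure.*

*Proof.* Let $\nu$ and $\mathbb W$ be given by Proposition 3.1, and put $\Sigma:=\operatorname{supp}\nu$. By Lemma 2.1, $\dim\mathbb W\ge Q-1$. By Lemma 2.3, it suffices to exclude $\mathbb W=\mathbb G$.

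In that case thickness gives $\mathcal LU_r\nu=0$ on $\Sigma$. By (2.1),
$$
\int|\nabla_{\mathrm H}N|^2(y^{-1}x)\,\psi\big(N(y^{-1}x)/r\big)\,d\nu(y)=0\qquad(x\in\Sigma,\ r>0).
$$
Multiply by $r^{-Q-1}$ and integrate over $r>R$. The double integral converges absolutely, because $\nabla_{\mathrm H}N$ is bounded and $h<Q$. Moreover
$$
\int_R^\infty\psi(s/r)\,r^{-Q-1}dr=R^{1-Q}s^{-1}\omega'(s/R)\le0.
$$
Since $R$ is arbitrary, $\nabla_{\mathrm H}N(y^{-1}x)=0$ for all distinct $x,y\in\Sigma$.

Fix two such points. Each function $(X_iN)(y^{-1}\cdot)$, cut off near $y$, belongs to $I(\Sigma)$. By thickness, all iterated horizontal derivatives of $N$ vanish at $y^{-1}x$. Since $V_1$ generates the Lie algebra, the full differential of $N$ vanishes there. This contradicts $N(\delta_rz)=rN(z)$. ∎

## 4 Rigidity at infinity of uniform measures

**From now on $Q\ge3$, $h=Q-1$, and $k$ is either $p_1$ or $\omega\circ N$.**

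Write $\lambda_e:=\lambda_{\mathbb V_e}$ and
$$
\alpha(\nu):=\min_{|e|=1}D(\nu,\lambda_e).
$$
This section is devoted to the following result.

**Theorem 4.1.** *There is $\varepsilon_0>0$ such that every $\nu\in\mathcal U$ with $\liminf_{r\to\infty}\alpha(\nu_{0,r})\le\varepsilon_0$ is flat.*

We need four lemmata. The first two concern potentials.

**Lemma 4.2.** *Let $\nu\in\mathcal U$, and suppose that*
$$
G_\nu(x):=\int_0^\infty\big(1-U_r\nu(x)\big)\,dr
$$
*converges locally uniformly. Then $G_\nu$ is continuous, vanishes on $\operatorname{supp}\nu$, and satisfies $\mathcal LG_\nu=c_0\nu$ in the sense of distributions. Here $c_0>0$ depends only on $k$.*

*Proof.* Lemma 2.1 gives $U_r\nu\le C$ and $|\mathcal LU_r\nu|\le Cr^{-2}$ on all of $\mathbb G$. The first two assertions follow.

For both kernels, a change of variables gives $\int_0^\infty k_r\,dr=c_0\Gamma$. Thus $-\mathcal L\int_0^Tk_r\,dr$ is the sum of $c_0$ times the Dirac mass and $\int_T^\infty\mathcal Lk_r\,dr$. Convolving with $\nu$, we get
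$$
\mathcal L\int_0^T(1-U_r\nu)\,dr=c_0\nu+\int_T^\infty\mathcal LU_r\nu\,dr=c_0\nu+O(1/T).
$$
Let $T\to\infty$. ∎

**Lemma 4.3.** *For $|e|=1$ we have $U_r\lambda_e(x)=g_e(\langle x_1,e\rangle/r)$, where $g_e$ is smooth and even and $g_e(0)=1$. There is $c>0$, independent of $e$, such that*
$$
g_e''(0)\le-c,\qquad \gamma_e:=\int_0^\infty\big(1-g_e(1/r)\big)\,dr\ge c.
$$

*Proof.* The form of the potential follows from invariance under $\mathbb V_e$. Evenness follows from the symmetry of $k$ and the normality of $\mathbb V_e$.

We have $g_e''(0)=\int\mathcal Lk\,d\lambda_e$. For $k=p_1$ this equals $-1/2$, since $\int p_t\,d\lambda_e=t^{-1/2}$. For $k=\omega\circ N$, formula (2.1) and polar coordinates on $\mathbb V_e$ give
$$
g_e''(0)=c_e\int_0^\infty\psi(s)s^{Q-2}ds=c_e\int_0^\infty\omega'(s)s^{Q-3}ds.
$$
Here $c_e>0$, because $X_uN(\exp u)=N(\exp u)>0$ for every unit $u\in V_1$ orthogonal to $e$. Hence $g_e''(0)<0$.

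Next, $G_{\lambda_e}(x)=\gamma_e|\langle x_1,e\rangle|$, so $\gamma_e>0$ by Lemma 4.2. Both $g_e''(0)$ and $\gamma_e$ are continuous in $e$, which gives the uniform bounds. ∎

For $\xi\in V_1\setminus\{0\}$, define $\vartheta(\xi)>0$ by
$$
\lambda_\xi=\vartheta(\xi)|\xi|^{-1}\mathcal H^{n-1}_{\rm eu}\llcorner\mathbb V_\xi.
$$
The function $\vartheta$ is continuous, even and homogeneous of degree one. If $f$ is smooth on an open set, $\nabla_{\mathrm H}f\neq0$, and $S=\{f=0\}$, put
$$
\sigma_S:=\vartheta(\nabla_{\mathrm H}f)\,|\nabla f|^{-1}\,\mathcal H^{n-1}_{\rm eu}\llcorner S.
$$
This measure depends only on $S$ and varies continuously under $C^1$ perturbations of $f$. It is the weak limit of $(2t)^{-1}\vartheta(\nabla_{\mathrm H}f)\mathbf 1_{\{|f|<t\}}\,dx$ as $t\to0$. Consequently
$$
(\sigma_S)_{x,r}=\sigma_{\delta_{1/r}(x^{-1}S)}.
$$
The next lemma extends an argument of [21].

**Lemma 4.4.** *Let $\nu\in\mathcal U$ have support $\Sigma$. Let $f$ be smooth on an open set $O$, with $\nabla_{\mathrm H}f\ne0$ and $\Sigma\cap O\subseteq S:=\{f=0\}$. Then $\Sigma\cap O$ is a union of components of $S$, and $\nu=\sigma_S$ on $\Sigma\cap O$.*

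*Proof.* Let $x_i\in\Sigma$ converge to $x\in O$, let $r_i\to0$, and put $\xi:=\nabla_{\mathrm H}f(x)$. The functions $r_i^{-1}f(x_i\delta_{r_i}z)$ converge to $\langle\xi,z_1\rangle$ in $C^1_{\rm loc}$. Thus $(\sigma_S)_{x_i,r_i}\rightharpoonup\lambda_\xi$. By Lemmata 2.1 and 2.3, also $\nu_{x_i,r_i}\rightharpoonup\lambda_\xi$.

Suppose that points $y_i\in S\setminus\Sigma$ converge to $x\in\Sigma\cap O$. Let $x_i\in\Sigma$ be nearest to $y_i$, and put $r_i:=d(x_i,y_i)$. Any limit of $\delta_{1/r_i}(x_i^{-1}y_i)$ belongs to $\mathbb V_\xi$ and has distance $1$ from $\operatorname{supp}\lambda_\xi$. This is absurd. Hence $\Sigma\cap O$ is open in $S$, and it is also closed in $S$.

Taking $x_i=x$ shows that $\nu(B(x,r))/\sigma_S(B(x,r))\to1$ at every $x\in\Sigma\cap O$. The differentiation theorem for doubling measures gives the last assertion. ∎

We also use the following form of the Phragmén–Lindelöf principle.

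**Lemma 4.5.** *Let $\Omega\subseteq\mathbb R^m$ be open and contained in the intersection of two open halfspaces with linearly independent normals. Let $G$ be continuous on $\overline\Omega$, harmonic in $\Omega$, zero on $\partial\Omega$, and of at most linear growth. Then $G=0$.*

*Proof.* Put the origin on the edge of the wedge, and use polar coordinates $(\varrho,\varphi)$ in the plane orthogonal to the edge. The wedge is then $\{|\varphi|<\varphi_0\}$ with $\varphi_0<\pi/2$. Choose $1<\beta<\beta'<\min\{2,\pi/(2\varphi_0)\}$ and set
$$
b:=\varrho^\beta\cos(\beta'\varphi)+\eta|x|^\beta.
$$
Since $\varrho^{\beta-2}\ge|x|^{\beta-2}$, the function $b$ is superharmonic in the wedge for small $\eta>0$. Also $b\ge\eta|x|^\beta$ there. The maximum principle gives $|G|\le tb$ in $\Omega$ for every $t>0$. ∎

*Proof of Theorem 4.1.* We write $o(1)$ for quantities that tend to zero with $\varepsilon_0$, uniformly in $\nu$. This uniformity follows from the compactness in Lemma 2.1.

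Suppose that $\nu$ is not flat, and put $\Sigma:=\operatorname{supp}\nu$. By Lemma 2.3, the set $\{x_1:x\in\Sigma\}$ spans $V_1$. Choose $r_i\to\infty$ and a unit vector $e$ such that
$$
\nu_{0,r_i}\rightharpoonup\nu_\infty,\qquad D(\nu_\infty,\lambda_e)\le\varepsilon_0.
$$

**Step 1: the support lies in a quadric.** The functions $U_1\nu_{0,r}$ are uniformly smooth. Hence, for $\|z\|\le1$,
$$
U_1\nu_{0,r}(z)=1+a_r(z_1)+q_r(z_1)+\ell_r(z_2)+O(\|z\|^3),
$$
where $a_r,\ell_r$ are linear forms and $q_r$ is a quadratic form, all uniformly bounded. For $x\in\Sigma$ and $r\ge\|x\|$, take $z=\delta_{1/r}x$. This gives
$$
r\,a_r(x_1)+q_r(x_1)+\ell_r(x_2)=O(\|x\|^3/r).\tag{4.1}
$$
Since the vectors $x_1$ span $V_1$, we have $|a_r|\le C_\nu/r$ for $r\ge1$. Therefore
$$
|U_r\nu(x)-1|\le\frac{C_\nu\|x\|+C\|x\|^2}{r^2}\qquad\big(x\in\mathbb G,\ r\ge\max\{1,\|x\|\}\big),\tag{4.2}
$$
where $C$ does not depend on $\nu$.

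Passing to a subsequence of $r_i$ in (4.1), we find a polynomial
$$
P(x)=a(x_1)+q(x_1)+\ell(x_2)
$$
vanishing on $\Sigma$. Its part $q+\ell$ is the Taylor term of weight two of $U_1\nu_\infty$ at $0$. By Lemma 4.3, we may normalize $P$ so that
$$
q(e)=1,\qquad q=\langle\cdot,e\rangle^2+o(1),\qquad \ell=o(1).
$$

The function $X_eP$ is affine in $x_1$, with linear part $2\langle x_1,e\rangle+o(1)$, and $X_e^2P=2$. Its zero set is therefore a coset $\bar x\,\mathbb W$, where $\bar x\in\exp(\mathbb Re)$, $\mathbb W=\mathbb V_{e'}$ and $e'=e+o(1)$. Every point of $\mathbb G$ has a unique expression $\bar x\,w\exp(se)$ with $w\in\mathbb W$, and
$$
P(\bar x\,w\exp(se))=s^2-R(w).
$$
Here $R$ is a polynomial on $\mathbb W$ of weighted degree at most two, whose part of weight two is $o(1)$.

Over each component of $\{R>0\}$ the quadric has two *sheets* $s=\pm\sqrt R$, on which $X_eP\ne0$. By Lemma 4.4, each sheet $S$ is either disjoint from $\Sigma$ or contained in it. In the latter case $\nu=\sigma_S$ on $S$.

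The polynomial $R$ is not constant. Otherwise $\Sigma$, which lies in no vertical hyperplane, would consist of two cosets of $\mathbb W$. This would give $\nu_\infty=2\lambda_{e'}\notin\mathcal U$.

It follows that $\{R=0\}$ is Haar-null in $\mathbb W$, so $\bar x\{R=0\}$ is $\nu$-null by Lemma 2.1. Hence $\Sigma$ is the closure of the union of the sheets it contains.

**Step 2: over each component, $\Sigma$ contains exactly one sheet.** Put
$$
R_i(w):=r_i^{-2}R(\delta_{r_i}w),\qquad M_i:=\max_{\mathbb W\cap B(0,1)}|R_i|.
$$
Then $\limsup M_i=o(1)$. The polynomials $R_i/M_i$ converge to a positive multiple $\widehat R$ of the top-weight part of $R$, and $\max_{\mathbb W\cap B(0,1)}|\widehat R|=1$.

We also have $\nu_{\bar x,r_i}\rightharpoonup\nu_\infty$. Thus $\widehat R(w)\ge0$ whenever $w\exp(se)\in\operatorname{supp}\nu_\infty$. Every point of $\mathbb W\cap B(0,1)$ is within $o(1)$ of such a $w$. Therefore
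$$
\widehat R\ge-o(1)\quad\text{on }\mathbb W\cap B(0,1).
$$
In particular $\widehat R$ is not odd under $w\mapsto-w$, so it has weight two. It equals $1$ at some point $w$ of the unit ball. For the horizontal vector $u:=w_1\in\mathbb W$ we get
$$
\widehat R(\pm u)=\tfrac12\big(\widehat R(w)+\widehat R(-w)\big)\ge\tfrac13.
$$

For every $v\in\mathbb W$, the function $t\mapsto R(v\exp(tu))$ is thus a quadratic polynomial with the same positive leading coefficient. Each point of $\{R>0\}$ can be joined to infinity inside this set by moving in direction $u$ or $-u$. Moreover, for large $t$, right translation by $\exp(\pm tu)$ carries any given compact path into $\{R>0\}$. Hence the only components of $\{R>0\}$ are $\Omega_+$ and $\Omega_-$, where $\Omega_\pm$ contains $\exp(\pm tu)$ for large $t$. They may coincide.

There are Euclidean balls $O_\pm\subseteq\mathbb W$, centred at $\pm u$ and of radius independent of $\nu$, on which $\widehat R\ge1/4$. For large $i$ we have $\delta_{r_i}O_\pm\subseteq\Omega_\pm$, and
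$$
\sqrt{R_i}=\sqrt{M_i}\,\sqrt{R_i/M_i}
$$
is $o(1)$ in $C^1(O_\pm)$.

Let $j_\pm\in\{0,1,2\}$ be the number of sheets over $\Omega_\pm$ contained in $\Sigma$. Choose a nonnegative bump function $\zeta_\pm$ of fixed shape in the coordinates $(w,s)$, equal to $1$ at $(\pm u,0)$ and supported in $O_\pm\times(-1,1)$. The continuity of $S\mapsto\sigma_S$ gives
$$
\int\zeta_\pm\,d\nu_\infty=j_\pm\int\zeta_\pm\,d\lambda_{e'}+o(1).
$$
Since $D(\nu_\infty,\lambda_{e'})=o(1)$, we conclude that $j_\pm=1$.

**Step 3: the support bounds a vertical convex set.** Suppose that $R(v)<0$ for some $v$. The polynomial $t\mapsto R(v\exp(tu))$ then has two simple zeros. The larger gives a point $w\in\overline{\Omega_+}$ with $R(w)=0$ and $X_uR(w)\ne0$.

By Step 2, $\bar xw\in\Sigma$. Since $X_uP(\bar xw)\ne0$, Lemma 4.4 shows that $\Sigma$ contains a neighbourhood of $\bar xw$ in $\{P=0\}$. It therefore contains both sheets over $\Omega_+$, contradicting Step 2.

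Thus $R\ge0$. Being affine in $w_2$, the polynomial $R$ depends only on $w_1$. Its square root is convex and is not affine, since a nonnegative affine function is constant.

If $\{R>0\}$ is connected, then $\Sigma$ is the graph of $\sqrt R$ or of $-\sqrt R$. Otherwise $R=L^2$ for an affine function $L$ of $w_1$, and $\Sigma$ is the graph of $\pm L$ or $\pm|L|$. The graphs of $\pm L$ are cosets of vertical hyperplanes and are excluded.

In every case, $\Sigma$ is the graph $s=\epsilon\sqrt{R(w_1)}$ for a sign $\epsilon$. The coordinates $(w_1,s)$ are affine functions of $x_1$. Hence
$$
\Sigma=\{x:x_1\in\partial\Omega\},\qquad \Omega:=\{\epsilon s>\sqrt{R(w_1)}\}\subseteq V_1.
$$
The convex set $\Omega$ lies in a wedge as in Lemma 4.5, and it contains $\epsilon te$ for large $t$. Since $\nu=\sigma_S$ on each of its sheets, $\nu$ is invariant under left translations by $[\mathbb G,\mathbb G]$.

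**Step 4: the Green potential.** By (4.2), the function $G_\nu$ of Lemma 4.2 is defined and has at most linear growth. It depends only on $x_1$, and on such functions $\mathcal L$ is the Euclidean Laplacian. Thus $G_\nu$ is harmonic in $\Omega$ and vanishes on $\partial\Omega$. Lemma 4.5 gives $G_\nu=0$ in $\Omega$.

Put $z:=\exp(\epsilon e)$. For large $i$,
$$
0=r_i^{-1}G_\nu(\delta_{r_i}z)=\int_0^\infty\big(1-U_r\nu_{0,r_i}(z)\big)\,dr.
$$
By (4.2), for large $i$ the integrand is bounded in absolute value by $C\min\{1,r^{-2}\}$, with $C$ independent of $\nu$. Letting $i\to\infty$, we obtain
$$
0=\int_0^\infty\big(1-U_r\nu_\infty(z)\big)\,dr=\gamma_e+o(1).
$$
For small $\varepsilon_0$ this contradicts Lemma 4.3. ∎

## 5 From density to rectifiability

**We keep the assumptions of Section 4.**

We first propagate flatness from one sequence of scales to all small scales, which proves Theorem 1.2. We then show that almost flat tangents suffice for rectifiability, which proves Theorem 1.3.

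### 5.1 Flatness of all tangents

**Proposition 5.1.** *For every $\varepsilon>0$ there is $\tau>0$ with the following property. If $\phi$ is $\tau$-pinched, then for $\phi$-almost every $x$ we have $\alpha(\nu)\le\varepsilon$ for all $\nu\in\theta(x)^{-1}\mathrm{Tan}_h(\phi,x)$.*

*Proof.* We may assume $\varepsilon\le\varepsilon_0$. We claim that there are $L>1$ and $\tau>0$ such that every $\nu\in\mathcal U_\tau$ has the following two properties.

(a) If $\alpha(\nu_{0,r})\le\varepsilon$ for $1\le r\le L$, then $\alpha(\nu)\le\varepsilon/2$.

(b) There are $y\in\operatorname{supp}\nu$ and $s>0$ such that $\alpha(\nu_{y,sr})<\varepsilon$ for $1\le r\le L$.

If (a) failed along sequences $L\to\infty$ and $\tau\to0$, a limit measure in $\mathcal U$ would contradict Theorem 4.1. Fix $L$ accordingly.

For $\nu\in\mathcal U$, the closure of $\{\nu_{y,s}:y\in\operatorname{supp}\nu,\ s>0\}$ is invariant by Lemma 2.1. It contains a flat measure by Proposition 3.2 or 3.3. Thus (b) holds on $\mathcal U$. It is an open condition in the compact space $\mathcal U_1$, so it holds on $\mathcal U_\tau$ for small $\tau$. This proves the claim.

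Let $x$ be as in Lemma 2.2, and consider the continuous function
$$
A(r):=\alpha\big(\theta(x)^{-1}\phi_{x,r}\big).
$$
By (b) and the invariance of the family of tangents, there are $r_i\to0$ such that $A<\varepsilon$ on $[r_i,Lr_i]$.

Suppose that $\limsup_{r\to0}A(r)>\varepsilon$. Let $s_i$ be the largest radius below $r_i$ with $A(s_i)=\varepsilon$. Then $A\le\varepsilon$ on $[s_i,Ls_i]$, and any limit of $\theta(x)^{-1}\phi_{x,s_i}$ contradicts (a). ∎

*Proof of Theorem 1.2.* Under (3) or (4), the measure $\phi$ is $0$-pinched. By Lemma 2.2 and Proposition 5.1, its lower and upper densities are positive and finite almost everywhere, and all its tangents are Haar measures of vertical hyperplanes. Theorem 2.4 gives (1).

Assume (1). The density bounds follow from Theorem 2.4. The spherical measure on a $C^1_{\mathrm H}$-hypersurface is locally $\mathscr P_{Q-1}$-rectifiable by [3, Proposition 1.2]. The locality of tangents [3, Section 2.2] then gives (2).

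Assume (2). Vertical hyperplanes are complemented. By [3, Theorem 1.3], for almost every $x$ the measures $\phi_{x,r}$ converge, as $r\to0$, to a nonzero Haar measure of a vertical hyperplane. By homogeneity this measure does not charge $\{N=1\}$, which gives (3). The bound $\phi(B(x,r))\le C_xr^{Q-1}$ allows us to test the convergence against $p_1$, which gives (4). ∎

### 5.2 Almost flat tangents

The next proposition is a stable form of Theorem 2.4. As in David–Semmes [8] and in [22], the idea is that a bilaterally flat set separates space, apart from holes of small total size.

**Proposition 5.2.** *Let $\eta:=10^{-3}$. Let $\phi$ be a finite measure whose lower and upper $(Q-1)$-densities are positive and finite almost everywhere. Suppose that, for almost every $x$ and every $\nu\in\mathrm{Tan}_h(\phi,x)$, there is a unit vector $e$ such that*
$$
\operatorname{dist}(\cdot,\mathbb V_e)<\eta\ \text{ on }\operatorname{supp}\nu\cap B(0,1),\qquad
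\operatorname{dist}(\cdot,\operatorname{supp}\nu)<\eta\ \text{ on }\mathbb V_e\cap B(0,1).\tag{5.1}
$$
*Then $\phi$ is $C^1_{\mathrm H}$-rectifiable.*

*Proof.* The upper density bound gives $\phi\ll\mathcal S^h$. By exhaustion, it suffices to show that every Borel set of positive measure meets some $C^1_{\mathrm H}$-hypersurface in positive measure.

Inside the given set choose a compact $E$ with $\phi(E)>0$ and
$$
\phi(B(y,r))\ge cr^h\qquad(y\in E,\ r<\bar r).\tag{5.2}
$$
At almost every $x\in E$, whenever $\phi_{x,r_i}\rightharpoonup\nu$, the sets $\delta_{1/r_i}(x^{-1}E)$ converge to $\operatorname{supp}\nu$. This follows from (5.2) and the Lebesgue density theorem.

After decreasing $\bar r$, we can therefore find a compact $F\subseteq E$ with $\phi(F)>0$ and the following property. For $x\in F$ and $r<\bar r$ there is a unit vector $e=e(x,r)$ such that
$$
\begin{aligned}
|\langle y_1-x_1,e\rangle|&\le\eta r&&\text{for }y\in E\cap B^\circ(x,r),\\
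\operatorname{dist}(y,E)&\le\eta r&&\text{for }y\in x\mathbb V_e\cap B^\circ(x,r).
\end{aligned}\tag{5.3}
$$
Fix a density point $x_*$ of $F$ at which the upper density is finite. For small $r_*>0$, put $B_*:=B^\circ(x_*,r_*)$ and $r_j:=2^{6-j}r_*$ for $j\ge0$.

**Step 1: coherent normals.** Consider pairs $(x,r_j)$ with $x\in F\cap B(x_*,3r_*)$. Call $(x,r)$ and $(x',r')$ *neighbours* if their radii are equal or consecutive and $d(x,x')\le s/2$, where $s:=\min\{r,r'\}$.

Let $e,e'$ be the normals of two neighbours, and let $u\perp e$ be a unit vector in $V_1$. The point $x\exp(su/4)$ is within $2\eta s$ of a point of $E\cap B^\circ(x',r')$. Applying (5.3) to this point and to $x$ gives $|\langle u,e'\rangle|\le24\eta$. Hence $e$ is within $1/40$ of $e'$ or of $-e'$.

Choose the signs so that $e(x,r_0)$ is close to $e(x_*,r_0)$ and $e(x,r_{j+1})$ is close to $e(x,r_j)$. Induction on $j$ then gives $|e-e'|\le1/40$ for all neighbours.

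**Step 2: the two sides.** For $z\in B_*\setminus F$ let $\rho=\rho(z):=\operatorname{dist}(z,F)$. Call $(x,r_j)$ *adapted* to $z$ if $d(x,z)<2\rho$ and $8\rho<r_j<32\rho$. Adapted pairs exist, and any two are neighbours.

Suppose that $\operatorname{dist}(z,E)>\rho/4$. For an adapted pair with normal $e$, set $t:=\langle z_1-x_1,e\rangle$. Applying (5.3) to $z\exp(-te)$ gives
$$
|t|\ge\rho/4-32\eta\rho>\rho/5.
$$
The values of $t$ for two adapted pairs differ by at most $2\rho/40+32\eta\rho<\rho/5$. Thus $\varsigma(z):=\operatorname{sign}t$ is well defined and locally constant on the open set $\{\operatorname{dist}(\cdot,E)>\rho/4\}$.

Take a Lipschitz function $\chi$ with values in $[0,1]$, equal to $0$ on $[0,1/3]$ and to $1$ on $[1/2,\infty)$. Define
$$
f:=\varsigma\,\chi\big(\operatorname{dist}(\cdot,E)/\rho\big)
$$
where $\varsigma$ is defined, and $f:=0$ elsewhere in $B_*$. The function $f$ is locally Lipschitz in $B_*\setminus F$, and there
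$$
|\nabla_{\mathrm H}f|\le C\rho^{-1}\mathbf 1_H,\qquad
H:=\{z\in B_*\setminus F:\operatorname{dist}(z,E)\le\rho/2\}.
$$

Let $e_*:=e(x_*,r_0)$. On the two balls $B\big(x_*\exp(\pm r_*e_*/2),r_*/20\big)$, condition (5.3) gives
$$
0.38\,r_*\le\operatorname{dist}(\cdot,E)\le\rho\le0.55\,r_*.
$$
The pair $(x_*,8r_*)$ is adapted to all their points. Hence $f=1$ on one ball and $f=-1$ on the other.

**Step 3: the variation of $f$.** If $z\in H$, then (5.2) gives
$$
\rho(z)^{-1}\le C\rho(z)^{-Q}\,\phi\big(B(z,3\rho(z)/4)\big).
$$
Every $y$ in the last ball satisfies $\rho(z)/4\le\operatorname{dist}(y,F)\le2\rho(z)$. Fubini's theorem therefore yields
$$
\int_{B_*\setminus F}|\nabla_{\mathrm H}f|\le C\,\phi\big(B(x_*,2r_*)\setminus F\big),\tag{5.4}
$$
with $C$ independent of $r_*$.

By (5.2), the $\delta$-neighbourhood of $F$ has Haar measure $O(\delta)$. Hence the locally Lipschitz functions $f\,\chi(\rho/\delta)$, extended by zero on $F$, have horizontal gradients bounded in $L^1(B_*)$ and converge to $f$. Thus $f$ has bounded horizontal variation.

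The Poincaré inequality and Step 2 give $|D_{\mathrm H}f|(B_*)\ge c\,r_*^h$. The right side of (5.4), divided by $r_*^h$, tends to zero with $r_*$. For small $r_*$ we conclude that
$$
|D_{\mathrm H}f|(F\cap B_*)>0.
$$

Multiply $f$ by a cutoff and apply the coarea formula. We obtain a set of locally finite horizontal perimeter whose perimeter measure charges $F$. By Theorem 2.5, $\mathcal S^h(F\cap S)>0$ for some $C^1_{\mathrm H}$-hypersurface $S$. Finally, (5.2) implies $\mathcal S^h\llcorner E\le C\phi$, so $\phi(F\cap S)>0$. ∎

*Proof of Theorem 1.3.* By Lemma 2.1 there is $\varepsilon>0$ such that every $\nu\in\mathcal U_1$ with $\alpha(\nu)\le\varepsilon$ satisfies (5.1). Take $\tau$ from Proposition 5.1, choosing the smaller of the values for the two kernels. Lemma 2.2 and Proposition 5.2 then give rectifiability.

Let $N'$ be as in the statement. Since
$$
B_{N'}(x,r)\subseteq B_N(x,r)\subseteq B_{N'}\big(x,(1+\tau)^{1/(Q-1)}r\big),
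$$
a measure with $(Q-1)$-density for $N'$ satisfies the hypothesis of the first part, and is therefore rectifiable. The converse follows as in the implication (2)$\Rightarrow$(3) of Theorem 1.2. ∎
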